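\documentclass[10pt,final]{article}

\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts, amssymb, amsmath, amsthm}
\usepackage{enumitem}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hi}{\mathsf{H}}
\newcommand{\He}{\mathsf{H}_{\approx}}
\newcommand{\tow}{\mathrm{tow}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\Par}{\mathrm{par}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Pick}{\mathrm{Pick}}
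\newcommand{\Good}{\mathrm{Good}}
\newcommand{\Same}{\mathrm{Same}}
\newcommand{\Bit}{\mathrm{Bit}}
\newcommand{\rel}{\mathrm{rel}}

\begin{document}

\title{The Cost of Eliminating Skolem Functions\\ from First-Order Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We answer Pudl\'ak's question of how much Skolem functions can shorten first-order proofs with cuts.
In logic with equality, one unary Skolem function yields a non-elementary speed-up.
There are sentences not containing $f$ that have proofs of size polynomial in $n$ from $\forall x. F(x,f(x))$, while their proofs from $\forall x \exists y. F(x,y)$ are as long as a tower of exponentials of height linear in $n$.
In logic without equality, the speed-up is exactly exponential.
Any number of Skolem functions can be removed from a proof of size $n$ at cost $2^{n^{O(1)}}$, and cost $2^{n^{\Omega(1)}}$ cannot be avoided.
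We also classify the sentences $\forall x \exists y. \varphi$ whose matrix is relational, quantifier-free, and equality-free.
In logic with equality their Skolem function can be removed at polynomial cost if the sentence is equivalent to one in the Separated Fragment, and only at non-elementary cost otherwise.
\end{abstract}

\section{Introduction}

Skolemization replaces an assumption $\forall x \exists y. \varphi(x,y)$ with $\forall x. \varphi(x,f(x))$ for a fresh function symbol $f$.
It has been a basic tool of logic for a century, and nearly every first-order theorem prover starts with it.
The new assumption has no new consequences in the old vocabulary, and Hilbert and Bernays \cite{HB39} showed how to remove $f$ from a given proof.
Their procedure, like the later ones based on cut elimination, may enlarge the proof by a tower of exponentials.
Pudl\'ak asked whether such growth is inherent \cite[Problem~22]{CK93}:
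is there a formula $\varphi$, with $\forall x \exists y. \varphi$ provable, for which the axiom $\forall x. \varphi(x,f(x))$ gives a superexponential speed-up over predicate calculus, measured by the number of symbols in proofs?
Avigad \cite{Avigad03} obtained a polynomial elimination for theories that can code finite functions.
Baaz, Hetzl, and Weller \cite{BHW12} showed that the cost is exponential when only cut-free proofs are admitted.
For unrestricted proofs in pure logic, we know of no earlier superpolynomial lower bound and no earlier elementary upper bound.

Our starting point is the \emph{range-restricted Skolemization} of Sturm, Voigt, and Weidenbach \cite{SVW16}.
If universal and existential variables never meet in an atom, then finitely many witnesses serve all arguments.
The Skolem function can then be defined by cases and adds little to a proof.
We study what happens when this separation is given up.
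A Skolem function then makes unboundedly many independent choices at once, whereas a proof without it needs a variable for every choice it wants to keep.
The size of the resulting gap depends on whether the logic has equality, and we determine it in both cases.
Our results are the following.
\begin{enumerate}[label=(\roman{*})]
	\item With equality, the Skolem function for $\exists z. F(x,z) \rightarrow F(x,y)$ gives a non-elementary speed-up (Theorem~\ref{thm:main}). This answers Pudl\'ak's question affirmatively, and it shows that the tower in the classical procedures is necessary.
	\item For relational, quantifier-free, equality-free $\varphi(x,y)$ there is no intermediate behavior in logic with equality. The cost is polynomial if $\forall x \exists y. \varphi$ is equivalent to a sentence of the Separated Fragment, and non-elementary otherwise (Theorem~\ref{thm:dichotomy}).
	\item Without equality, Skolem functions can be eliminated at single exponential cost (Theorem~\ref{thm:upper}). So in this setting the answer to Pudl\'ak's question is negative.
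	\item The exponential cost in (iii) is necessary (Theorem~\ref{thm:lower}).
\end{enumerate}
All lower bounds come from one construction, given in Section~\ref{sec:choice}.
Section~\ref{sec:ar} draws consequences for Skolem normal forms and the $\varepsilon$-calculus, and Section~\ref{sec:related} discusses earlier work and open problems.

\section{Preliminaries}

Formulas are built with $\neg$, $\rightarrow$, and $\forall$; the other logical symbols are abbreviations.
We write $\approx$ for equality.
Constants count as function symbols, and a formula is \emph{relational} if it contains no function symbol.
The \emph{size} of a formula or proof is the number of symbol occurrences in it.
We set $\tow(0) := 0$ and $\tow(n+1) := 2^{\tow(n)}$.

We fix a Hilbert-style calculus $\Hi$ for formulas without equality.
Its axioms are the instances of a finite complete list of propositional schemes, and the \emph{instantiation axioms} $(\forall x. \psi) \rightarrow \psi[x/t]$ with $t$ substitutable for $x$.
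Its rules are modus ponens and \emph{generalization}, which infers $\chi \rightarrow \forall x. \psi$ from $\chi \rightarrow \psi$ if $x$ is not free in $\chi$.
The calculus $\He$ adds $x \approx x$ and the congruence axioms, stated with variables, for $\approx$ and for all predicate and function symbols.
A proof from a set of sentences is a sequence of formulas, called \emph{lines}.

These calculi are polynomially equivalent to natural deduction and to the sequent calculus with cut, see \cite{Pudlak98}.
Our results therefore hold for those systems too, and we describe formal proofs in the style of natural deduction.
A formula or proof depending on a parameter $n$ is \emph{short} if its size is $n^{O(1)}$.

\begin{definition}[Cost of elimination]
	Let $\varphi(\vec x, y_1, \ldots, y_\ell)$ be a formula and let $f_1, \ldots, f_\ell$ be fresh function symbols.
	The \emph{Skolem axiom} for $\varphi$ is $\forall \vec x. \varphi(\vec x, f_1(\vec x), \ldots, f_\ell(\vec x))$.
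	We let $\cost_\varphi(n)$ be the least $m$ with the following property.
	If a sentence $\theta$ not containing the $f_i$ has an $\He$-proof of size at most $n$ from the Skolem axiom, then $\theta$ has an $\He$-proof of size at most $m$ from $\forall \vec x \exists \vec y. \varphi$.
\end{definition}

The classical procedures give $\cost_\varphi(n) \leq \tow(n^{O(1)})$, cf.\ \cite{Avigad03}.

The \emph{Separated Fragment (SF)} \cite{SVW16} consists of the sentences $\exists \vec z\, \forall \vec x_1 \exists \vec y_1 \ldots \forall \vec x_k \exists \vec y_k. \psi$, with $\psi$ quantifier-free, in which no atom contains both a variable from some $\vec x_i$ and a variable from some $\vec y_j$.
We consider only relational SF sentences.
SF contains all relational $\exists^*\forall^*$ sentences, and every SF sentence is equivalent to one of these \cite[Sections 3 and 4]{SVW16}.

\section{Simultaneous Choices and the Number of Variables}\label{sec:choice}

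Our sentences speak about $K$ disjoint nonempty sets.
They say that pairs of elements from different sets are colored with $M$ colors, subject to a condition on triangles.
No such coloring exists on $K$ elements taken from the $K$ sets, and a Skolem function provides such elements.
On the other hand, a coloring of up to $M$ elements can always be extended by one more.
Hence a proof with fewer than $M$ variables finds no contradiction.

\begin{definition}[Dispersed formulas]\label{def:dispersed}
	A relational, equality-free formula $\varphi(x,y)$ is \emph{dispersed} if $\forall x \exists y. \varphi$ has a model $\A$ with elements $a_0, a_1, \ldots$ such that the sets $W_i := \{ b \mid \A \models \varphi(a_i,b) \}$ are pairwise disjoint and contain none of the $a_j$.
\end{definition}

\begin{example}\label{ex:F}
	Take distinct elements $a_i, b_i$ for $i \in \N$, and let $F$ consist of all pairs $(a_i,b_i)$ and $(b_i,b_i)$.
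	This structure shows that $F(x,y)$ is dispersed.
	It shows the same for $\varphi_0(x,y) := (\exists z. F(x,z)) \rightarrow F(x,y)$.
	Notice that $\forall x \exists y. \varphi_0$ is valid.
\end{example}

For the rest of this section we fix a dispersed formula $\varphi$.

\subsection{The sentences $T_n$}

\begin{lemma}\label{lem:trap}
	Let $M \geq 16$ and $K := M^2$.
	There are residues $r_{ijk}$, for $0 \leq i<j<k<K$, with the following property.
	For every map $c$ from the pairs $i<j<K$ to $\{0, \ldots, M-1\}$ there are $i<j<k$ such that $c(i,j) + c(i,k) + c(j,k) \equiv r_{ijk} \pmod M$.
\end{lemma}
\begin{proof}
	Choose the residues uniformly and independently.
	The expected number of maps $c$ that violate the claim is
	\[ M^{\binom K2} \Bigl(1 - \frac 1M\Bigr)^{\binom K3} \;\leq\; \exp\Bigl( \tbinom K2 \Bigl( \ln M - \frac{K-2}{3M} \Bigr) \Bigr) \;<\; 1 . \qedhere \]
\end{proof}

Given $M \geq 16$, fix such residues and build a structure $\U_M$ as follows.
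Start from the model $\A$ in Definition~\ref{def:dispersed}.
Replace every element of $\bigcup_i W_i$ by infinitely many copies, and pull all relations back along the projection onto $\A$.
Since $\varphi$ is equality-free, the projection preserves its truth value.
In particular $\forall x \exists y. \varphi$ remains true.

Identify $a_i$ with the number $i$, and add fresh predicates for the following relations on numbers:
\begin{itemize}
	\item the sets $\N$, $\{0\}$, $\{i \mid i<K\}$, and $\{a \mid a<M\}$, and the order $<$;
	\item the graph of the function $e(p,q) := p + 2^q$;
	\item $\Bad(i,j,k,a,b,c)$, meaning $i<j<k<K$ and $a+b+c \equiv r_{ijk} \pmod M$;
	\item $\In(s,i,j,a)$, meaning that $(i,j,a)$ belongs to the $s$-th finite set of triples of numbers;
	\item $\Cov(s,p)$, meaning that for each of the first $p$ pairs $i<j<K$ in a fixed enumeration (for all pairs, if there are fewer than $p$) we have $\In(s,i,j,a)$ for some $a<M$.
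\end{itemize}
One more ternary predicate symbol, $\Col$, is left uninterpreted.

In the formulas of this section, the variables $y, y', y''$ are unrestricted and all other displayed variables are relativized to the predicate for $\N$.
Bounds such as $i<K$ stand for the corresponding unary predicates, so the formulas do not depend on $M$.
Terms built from $0$ and $e$ are abbreviations, to be unfolded with the predicates above.
We write $1$ for $e(0,0)$ and $p+1$ for $e(p,0)$.
The terms $t_0 := 0$ and $t_{n+1} := e(0,t_n)$ denote $\tow(n)$.

The relational sentence $T_n$ is the conjunction of the following.
\begin{enumerate}[label=(T\arabic{*})]
	\item There is exactly one zero, $e$ is a total function on numbers, $0 \not\approx 1$, and $\forall p q.\; e(p,q+1) \approx e(e(p,q),q)$.
	\item $\exists s.\; \Cov(s,0) \wedge \forall i j a. \neg \In(s,i,j,a)$.
	\item $\forall s p.\; \Cov(s,p) \rightarrow \exists i{<}j{<}K\; \forall a{<}M\; \exists s'.\; \Cov(s',p+1) \wedge s' \subseteq s \cup \{(i,j,a)\}$.\\
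		The inclusion is expressed with $\In$ and $\approx$.
	\item $\forall s.\; \Cov(s,t_n) \rightarrow \exists i{<}j{<}k{<}K\; \exists abc.\;$\\
		\hspace*{4ex}$\In(s,i,j,a) \wedge \In(s,i,k,b) \wedge \In(s,j,k,c) \wedge \Bad(i,j,k,a,b,c)$.
	\item $\forall i{<}j{<}K\; \forall y y'.\; \varphi(i,y) \wedge \varphi(j,y') \rightarrow \exists a{<}M.\; \Col(y,y',a)$.
	\item $\forall i{<}j{<}k{<}K\; \forall abc\; \forall y y' y''.\; \varphi(i,y) \wedge \varphi(j,y') \wedge \varphi(k,y'')$\\
		\hspace*{4ex}$\wedge\; \Col(y,y',a) \wedge \Col(y,y'',b) \wedge \Col(y',y'',c) \rightarrow \neg\Bad(i,j,k,a,b,c)$.
\end{enumerate}
The size of $T_n$ is $O(n)$.
The conjuncts (T1)--(T3) are true in $\U_M$.
By Lemma~\ref{lem:trap}, so is (T4) whenever $M^4 \leq \tow(n)$.

\subsection{Short refutations from a choice of elements}

\begin{lemma}\label{lem:short}
	Let $\Pick(i,y)$ be a short formula, possibly with parameters.
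	Suppose that
	\begin{enumerate}[label=(P\arabic{*})]
		\item $\forall i{<}K\; \exists y.\; \Pick(i,y) \wedge \varphi(i,y)$ and
		\item $\forall i{<}K\; \forall y y'.\; \Pick(i,y) \wedge \Pick(i,y') \rightarrow y \approx y'$
	\end{enumerate}
	have short proofs from some assumptions that include $T_n$.
	Then a contradiction has a short proof from these assumptions.
\end{lemma}
\begin{proof}
	Call a formula $I(q)$ \emph{inductive} if $I(0)$ and $\forall q.\, I(q) \rightarrow I(q+1)$ hold.
	Put
	\begin{align*}
		\Good(s) &:= \forall i j a.\; \In(s,i,j,a) \rightarrow \exists y y'.\; \Pick(i,y) \wedge \Pick(j,y') \wedge \Col(y,y',a), \\
		J(q) &:= \exists s.\; \Cov(s,q) \wedge \Good(s).
	\end{align*}
	We have $J(0)$ by (T2).
	Suppose $s$ witnesses $J(q)$.
	Take $i<j<K$ from (T3), elements $y,y'$ for $i,j$ from (P1), and a color $a$ for $y,y'$ from (T5).
	The set $s'$ that (T3) provides for $a$ witnesses $J(q+1)$.
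	So $J$ is inductive.

	We now derive $J(t_n)$ by the standard method of shortening inductive formulas, see \cite{Pudlak98}.
	We need short formulas $J_0, \ldots, J_n$ and short proofs of $J_0(q) \leftrightarrow J(q)$ and
	\begin{equation}\label{eq:jump}
		J_{k+1}(q) \;\leftrightarrow\; \forall p.\; J_k(p) \rightarrow J_k(e(p,q)).
	\end{equation}
	Reading (\ref{eq:jump}) as a definition would double the size in each step.
	Following the idea of \cite{FR79}, we carry a truth value along instead.
	Let $H_0(q,b)$ be $J(q) \leftrightarrow b \approx 1$, and let $H_{k+1}(q,b)$ be
	\begin{align*}
		\forall p\, \exists r\, \exists a, a' \in \{0,1\}.\;
		&\bigl[ (b \approx 1 \wedge r \approx p \wedge (a \approx 0 \vee a' \approx 1)) \vee (b \approx 0 \wedge a \approx 1 \wedge a' \approx 0) \bigr] \\
		&\wedge\; \forall w c.\; \bigl[ (w \approx r \wedge c \approx a) \vee (w \approx e(r,q) \wedge c \approx a') \bigr] \rightarrow H_k(w,c).
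	\end{align*}
	This formula contains $H_k$ only once.
	Set $J_k(q) := H_k(q,1)$.
	Suppose we have derived $\forall q.\, H_k(q,0) \leftrightarrow \neg J_k(q)$.
	Then $H_{k+1}(q,1)$ unfolds to the right-hand side of (\ref{eq:jump}), and $H_{k+1}(q,0)$ unfolds to its negation.
	In $n$ such steps we obtain all instances of (\ref{eq:jump}).

	If $J_k$ is inductive, then so is $J_{k+1}$.
	Indeed, $J_{k+1}(0)$ is the successor clause for $J_k$, and $J_{k+1}(q+1)$ follows by applying $J_{k+1}(q)$ twice and using (T1).
	Moreover, $J_k(0)$ gives $J_{k+1}(q) \rightarrow J_k(e(0,q))$.
	Starting from $J_n(t_0)$, we thus derive $J_{n-1}(t_1), \ldots, J_0(t_n)$.

	Finally, let $s$ witness $J(t_n)$, and take $i,j,k,a,b,c$ from (T4).
	Let $y,y',y''$ be the elements that (P1) provides for $i,j,k$.
	From $\Good(s)$ and (P2) we get $\Col(y,y',a)$, $\Col(y,y'',b)$, and $\Col(y',y'',c)$.
	This contradicts (T6).

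	The argument consists of $O(n)$ steps.
	Each of them is a fixed derivation applied to short formulas, together with replacements of equals in short formulas.
\end{proof}

\subsection{Refutations with few variables}

Fix $M$ and write $\U$ for $\U_M$.
An element $u$ is a \emph{token of index $i$} if $i<K$ and $\U \models \varphi(i,u)$.
Every token has a unique index, and no number is a token.
Two copies of the same element of $\A$ are \emph{twins}.
Every token has infinitely many twins, and swapping two twins is an automorphism of $\U$.

A \emph{coloring} of a finite set $S$ of elements assigns a color $a<M$ to every pair of tokens in $S$ with different indices.
We require that the three colors on tokens of indices $i<j<k$ never sum to $r_{ijk}$ modulo $M$.

\begin{lemma}[Amalgamation]\label{lem:amalg}
	Let $S_0 \subseteq S$, $|S| \leq M$, and $u \notin S$.
	If a coloring of $S$ and a coloring of $S_0 \cup \{u\}$ agree on $S_0$, then some coloring of $S \cup \{u\}$ extends both.
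\end{lemma}
\begin{proof}
	Go through the elements $v \in S \setminus S_0$ one at a time, and color the pair $\{u,v\}$ if it needs a color.
	Each $w$ that lies in $S_0$ or has been treated before excludes at most one color, through the triangle $\{u,v,w\}$.
	There are fewer than $M$ such $w$.
\end{proof}

We now evaluate relational sentences $\psi$ with parameters from $\U$.
Let $\Par(\psi)$ be the set of parameters occurring in $\psi$.
For a coloring $c$ of a set containing $\Par(\psi)$, define $c \Vdash \psi$ as follows.
\begin{itemize}
	\item $c \Vdash \Col(u,v,a)$ if $u,v$ are tokens, $u$ has the smaller index, and $c$ gives $\{u,v\}$ the color $a$.
	\item All other atoms, including equations, are evaluated in $\U$. Predicates foreign to $\U$ are empty.
	\item The connectives are evaluated classically.
	\item $c \Vdash \forall x. \psi(x)$ if $c' \Vdash \psi(u)$ holds for every element $u$ and every coloring $c'$ of $\Par(\forall x. \psi) \cup \{u\}$ that agrees with $c$ on $\Par(\forall x. \psi)$.
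\end{itemize}
By construction, whether $c \Vdash \psi$ depends only on the restriction of $c$ to $\Par(\psi)$.
It is also unaffected if two twins are swapped in both $c$ and $\psi$.
Call a formula $\psi(\vec x)$ \emph{forced} if $c \Vdash \psi(\vec u)$ for all $\vec u$ and all colorings $c$ of the entries of $\vec u$.

\begin{lemma}\label{lem:forced}
	The sentences (T5) and (T6) are forced, provided that $\varphi$ has at most $M$ variables.
	So is every relational sentence without $\Col$ that is true in $\U$ and has at most $M$ variables.
\end{lemma}
\begin{proof}
	By Lemma~\ref{lem:amalg} with $S_0 = \emptyset$, a coloring of at most $M$ elements extends to any further element.
	Induction on formulas therefore shows that $\Vdash$ agrees with truth in $\U$ on formulas without $\Col$ that have at most $M$ variables.
	This applies in particular to $\varphi$.
	Then (T5) and (T6) restate the definition of a coloring.
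\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
	Suppose a relational sentence $\theta$ has an $\He$-proof from forced sentences, and every line of the proof has fewer than $M$ free variables.
	Then $\theta$ is forced.
\end{lemma}
\begin{proof}
	First replace, in every atom, each argument that is not a variable by one new variable $z$.
	Instantiation axioms and rule applications keep their form, and congruence axioms for function symbols now have the conclusion $z \approx z$.
	Every line has at most $M$ free variables.
	We show that all lines are forced.

	This is clear for propositional axioms and equality axioms.
	For an instantiation axiom, suppose $c \Vdash \forall x. \psi(x)$ and let $u$ be the value of the substituted variable.
	The restriction of $c$ to $\Par(\forall x. \psi) \cup \{u\}$ is one of the colorings $c'$ in the clause for $\forall$.
	Hence $c \Vdash \psi(u)$.
	If $x$ is not free in $\psi$, use $u = 0$.
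	For modus ponens, assign $0$ to the free variables that occur only in the premises.
	This requires no new colors.

	For generalization, let $\chi \rightarrow \psi$ be forced.
	Fix values for the free variables of $\chi \rightarrow \forall x. \psi$, let $S$ be the set of these values, and let $c$ be a coloring of $S$ with $c \Vdash \chi$.
	Put $S_0 := \Par(\forall x. \psi)$.
	Consider any $u$ and any coloring $c'$ of $S_0 \cup \{u\}$ that agrees with $c$ on $S_0$.
	We have to show $c' \Vdash \psi(u)$.

	If $u \in S_0$ or $u$ is not a token, then $c$ already is a coloring of $S \cup \{u\}$ that extends $c'$.
	Otherwise we may assume $u \notin S$, after swapping $u$ with a twin outside $S$ in $c'$ and $\psi(u)$.
	Then Lemma~\ref{lem:amalg} gives a common extension of $c$ and $c'$.
	In both cases the common extension satisfies $\chi$, and therefore $\psi(u)$.
	So $c' \Vdash \psi(u)$.
\end{proof}

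\section{Skolem Functions in Logic with Equality}

\begin{theorem}\label{thm:main}
	Let $\varphi(x,y)$ be dispersed.
	Then $\neg T_n$ has an $\He$-proof of size $n^{O(1)}$ from $\forall x. \varphi(x,f(x))$.
	For all large $n$, every $\He$-proof of $\neg T_n$ from $\forall x \exists y. \varphi$ contains a line with at least $\tow(n-1)$ free variables.
	Consequently, $\cost_\varphi(n) \geq \tow(n^{\Omega(1)})$.
\end{theorem}
\begin{proof}
	Take $\Pick(i,y) := y \approx f(i)$.
	Then (P1) follows from the Skolem axiom, and (P2) from the equality axioms.
	Lemma~\ref{lem:short} gives the short proof.

	For the lower bound let $M := \tow(n-1)$.
	For large $n$ we have $M^4 \leq 2^M = \tow(n)$, and $M$ exceeds the number of variables in $\varphi$ and $T_n$.
	By Lemma~\ref{lem:forced}, both $\forall x \exists y. \varphi$ and $T_n$ are forced.
	So $\neg T_n$ is not forced, and Lemma~\ref{lem:sound} applies.
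\end{proof}

For the formula $\varphi_0$ of Example~\ref{ex:F}, the sentence $\forall x \exists y. \varphi_0$ is provable in pure logic.
Theorem~\ref{thm:main} thus gives the speed-up that Pudl\'ak asked for.

\subsection{The role of separation}

\begin{proposition}\label{prop:SF}
	Let $\sigma := \forall \vec x \exists \vec y. \varphi$ with $\varphi$ relational and quantifier-free.
	Then $\sigma$ is equivalent to an SF sentence if and only if, for some $m \geq 1$, it entails
	\[ \rho_m := \exists z_1 \ldots z_m \forall \vec x.\; \textstyle\bigvee_{\vec w} \varphi(\vec x, \vec w), \]
	where $\vec w$ ranges over the tuples of variables from $\vec x$ and $\vec z$ that have the length of $\vec y$.
	In this case $\cost_\varphi(n) \leq n^{O(1)}$.
\end{proposition}
\begin{proof}
	The sentence $\rho_m$ belongs to SF and entails $\sigma$, which gives one direction.
	Conversely, let $\sigma$ be equivalent to an SF sentence, and hence to some $\exists z_1 \ldots z_m \forall \vec u. \chi$ with $\chi$ quantifier-free and $m \geq 1$.
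	In a model of $\sigma$, fix suitable values $\vec c$ for $\vec z$.
	For any $\vec a$, the substructure on the entries of $\vec a$ and $\vec c$ is again a model of $\sigma$.
	So it contains witnesses for $\vec a$, and $\rho_m$ holds.

	Now fix a proof of $\rho_m$ from $\sigma$, and introduce the $z_i$ as parameters.
	Define $(f_1(\vec x), \ldots, f_\ell(\vec x))$ to be the first tuple $\vec w$ for which $\varphi(\vec x, \vec w)$ holds.
	The graphs of these functions are given by fixed formulas, which are provably total and functional and satisfy the Skolem axiom.
	Unfolding terms with these graphs is the usual elimination of defined function symbols.
	It has polynomial cost.
\end{proof}

\begin{theorem}\label{thm:dichotomy}
	Let $\varphi(x,y)$ be relational, quantifier-free, and equality-free.
	If $\forall x \exists y. \varphi$ is equivalent to an SF sentence, then $\cost_\varphi(n) \leq n^{O(1)}$.
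	Otherwise $\cost_\varphi(n) \geq \tow(n^{\Omega(1)})$.
\end{theorem}
\begin{proof}
	By Proposition~\ref{prop:SF} and Theorem~\ref{thm:main}, it suffices to show that $\varphi$ is dispersed if $\forall x \exists y. \varphi$ entails no $\rho_m$.
	By compactness, there is then a model $\A$ of $\forall x \exists y. \varphi$ in which all $\rho_m$ fail.

	Say that a set $Z$ \emph{serves} $a$ if $\varphi(a,b)$ holds for some $b \in Z \cup \{a\}$.
	No finite set serves all elements of $\A$.
	There are finitely many atomic types of single elements.
	So for some type $\tau$, no finite set serves all elements of type $\tau$.
	Two facts follow.
	First, $\neg\varphi(a,a)$ holds for the elements $a$ of type $\tau$.
	Second, for every $b$ there is an element $\hat b$ of type $\tau$ with $\neg\varphi(\hat b, b)$.

	Fix $a$ of type $\tau$.
	Take disjoint copies $\A_0, \A_1, \ldots$ of $\A$, and let $a_i$ be the copy of $a$ in $\A_i$.
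	For $j \neq i$ and the copy $b_j \in \A_j$ of an element $b$, define the relations on $\{a_i, b_j\}$ by pulling back from $\A$.
	If $b \neq a$, use the map $a_i \mapsto \hat b$, $b_j \mapsto b$.
	If $b = a$, map both elements to $a$.
	These maps preserve the types of single elements, so the definitions are compatible.
	All remaining atoms are false.

	Every element still has a witness in its own copy of $\A$.
	Since $\varphi$ is quantifier-free and equality-free, all witnesses for $a_i$ lie in $\A_i \setminus \{a_i\}$.
	Hence $\varphi$ is dispersed.
\end{proof}

\section{Skolem Functions in Logic without Equality}

The short proofs in Theorem~\ref{thm:main} rely on the congruence axiom for $f$.
Without it, two elements that represent the same number may receive different witnesses.
We show that this reduces the speed-up to a single exponential.

\subsection{An exponential lower bound}

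\begin{theorem}\label{thm:lower}
	There are short, relational, equality-free sentences $T'_n$ with the following properties.
	The sentence $\neg T'_n$ has a short $\Hi$-proof from $\forall x. F(x,f(x))$ and $\forall x z. G(x,z,g(x,z))$.
	For all large $n$, every $\Hi$-proof of $\neg T'_n$ from $\forall x \exists y. F(x,y)$ and $\forall x z \exists y. G(x,z,y)$ has size at least $2^n$.
\end{theorem}
\begin{proof}
	Let $\varphi := F(x,y)$, $M := 2^n$, and $m := 2n$, so that $K = 2^m$.
	Expand $\U_M$ by letting $G(x,z,y)$ mean $y = 2z+x$ if $x$ and $z$ are numbers, and $y = 0$ otherwise.
	Swapping twins is still an automorphism.
	Add to $T_n$ two true statements:
	\begin{itemize}
		\item $G$ is functional in its last argument.
		\item For each $i<K$ there is exactly one tuple $b_1, \ldots, b_m \in \{0,1\}$ for which there exist $q_1, \ldots, q_{m+1}$ with $q_1 \approx i$, $q_{m+1} \approx 0$, and $G(b_j, q_{j+1}, q_j)$ for all $j \leq m$.
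	\end{itemize}
	To obtain $T'_n$, replace $\approx$ by a new predicate $E$.
	Then add that $E$ is an equivalence relation and a congruence for all predicates that occur.

	Interpret $E$ as the identity.
	For large $n$, the sentence $T'_n$ and the two $\forall\exists$ assumptions are then forced, by Lemma~\ref{lem:forced} and because the congruence axioms for $\Col$ are trivially forced.
	Lemma~\ref{lem:sound} gives the lower bound.

	For the short proof, assume $T'_n$ and introduce parameters $o$ and $\iota$ representing $0$ and $1$.
	Put $t(\vec b) := g(b_1, g(b_2, \ldots g(b_m, o) \ldots))$.
	Let $\Same_j(b,b')$ say that $E(b,b')$ holds and that
	\[ E\bigl( f(t(b_1, \ldots, b, \ldots, b_m)),\; f(t(b_1, \ldots, b', \ldots, b_m)) \bigr) \]
	holds for all values of the other arguments, where $b$ and $b'$ stand at position $j$.
	This is provably an equivalence relation.
	Define
	\begin{align*}
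		\Bit_j(b) &:= \Same_j(b,o) \vee \Same_j(b,\iota), \\
		\Pick(i,y) &:= \exists \vec b.\; \textstyle\bigwedge_j \Bit_j(b_j) \wedge E(i,t(\vec b)) \wedge E(y, f(t(\vec b))).
	\end{align*}

	We check (P1) and (P2), with $E$ in place of $\approx$.
	Given $i<K$, take its binary digits.
	For each $j$ separately, either $o$ or $\iota$ is an element $b_j$ that satisfies $\Bit_j$ and is $E$-related to the $j$-th digit.
	The Skolem axiom for $g$ and functionality of $G$ give $E(i,t(\vec b))$.
	The Skolem axiom for $f$ then gives (P1).

	For (P2), let $\vec b$ and $\vec b'$ witness $\Pick(i,y)$ and $\Pick(i,y')$.
	Uniqueness of the digits gives $E(b_j,b'_j)$ for all $j$.
	Since $\neg E(o,\iota)$, we get $\Same_j(b_j,b'_j)$.
	Replacing one argument at a time yields $E(f(t(\vec b)), f(t(\vec b')))$, and hence $E(y,y')$.

	The proof of Lemma~\ref{lem:short} uses equality only as a congruence for the predicates of $T_n$ and for the two arguments of $\Pick$.
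	The relation $E$ is provably such a congruence.
	So that proof goes through in $\Hi$.
\end{proof}

\subsection{An exponential upper bound}

We treat several Skolem functions at once, in the form in which they arise in Skolem normal forms.
A \emph{system of Skolem axioms} for $f_1, \ldots, f_r$ consists of one sentence
\[ \forall \vec x.\; \varphi_j(\vec x, \vec t_j, f_j(\vec x)) \]
for each $j$.
Here $\varphi_j(\vec x, \vec z, y)$ contains none of $f_1, \ldots, f_r$, and every entry of $\vec t_j$ has the form $f_i(x_1, \ldots, x_\ell)$ for some $i<j$ and some initial segment $x_1, \ldots, x_\ell$ of $\vec x$.
The tuple $\vec t_j$ may be empty.
We put $\sigma_j := \forall \vec x \vec z\, \exists y. \varphi_j$.

\begin{theorem}\label{thm:upper}
	Let $\theta$ be a sentence not containing $f_1, \ldots, f_r$.
	Suppose $\theta$ has an $\Hi$-proof from a system of Skolem axioms, and the proof and the axioms have total size $n$.
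	Then $\theta$ has an $\Hi$-proof of size $2^{n^{O(1)}}$ from $\sigma_1, \ldots, \sigma_r$.
\end{theorem}

In the rest of this section, \emph{small} means of size $2^{n^{O(1)}}$.
The idea is to let a quantifier choose, together with an element, witnesses for all relevant Skolem terms that involve it.
It also chooses which of these terms are to be treated alike.
To keep the relevant terms few, we record being alike separately for each position at which a term may be used.

\subsubsection*{Preparations}

\emph{Ordinary function symbols.}
We first reduce to the case where $\theta$ and the $\varphi_j$ are relational and all function symbols in the proof are among the $f_j$.
For each other function symbol $g$, introduce a predicate $G_g$ and the Skolem axiom $\forall \vec x. G_g(\vec x, g(\vec x))$.
Introduce binary predicates $E_0, \ldots, E_n$ as well.
Let $\Gamma$ say that $E_0 \supseteq \ldots \supseteq E_n$ are equivalence relations, that $E_0$ is a congruence for the original predicates, and that
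\[ G_g(\vec x, y) \wedge G_g(\vec x', y') \wedge \textstyle\bigwedge_i E_{k+1}(x_i,x'_i) \rightarrow E_k(y,y') \qquad (k<n). \]
For a formula $\xi$ without the $f_j$, let $\xi^\rel$ arise by unfolding each atom, using an existentially quantified variable and a $G_g$-atom for every non-variable subterm.

Assume $\Gamma$ and the new Skolem axioms.
By induction on $h$, the variable standing for a term of height $h$ is $E_{n-h}$-related to that term.
Hence $\xi \leftrightarrow \xi^\rel$ has a short proof for $\xi \in \{\theta, \varphi_1, \ldots, \varphi_r\}$.
It follows that $\Gamma \rightarrow \theta^\rel$ has a short proof from the system of Skolem axioms for the $G_g$ and the $\varphi_j^\rel$.

The relational case turns this into a small proof without Skolem axioms.
In that proof substitute the following small formulas for the new predicates:
\begin{align*}
	E_0(x,y) &:= \textstyle\bigwedge_{R,i} \forall \vec z.\; R(\ldots, x, \ldots) \leftrightarrow R(\ldots, y, \ldots), \\
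	E_{k+1}(x,y) &:= E_k(x,y) \wedge \textstyle\bigwedge_{g,i} \forall \vec z.\; E_k\bigl( g(\ldots, x, \ldots), g(\ldots, y, \ldots) \bigr), \\
	G_g(\vec x, y) &:= E_n(g(\vec x), y).
\end{align*}
Here $R$ ranges over the original predicates, $x$ and $y$ stand at position $i$, and $\vec z$ fills the other positions.
After the substitution, $\Gamma$ and $\forall \vec x. G_g(\vec x, g(\vec x))$ have small proofs in pure logic.
So do the equivalences $\xi \leftrightarrow \xi^\rel$, and we obtain a small proof of $\theta$ from the $\sigma_j$.

\emph{Equality in the target proof.}
In the relational case it suffices to construct a small $\He$-proof without function symbols.
Replacing $\approx$ by the formula $E_0$ above makes all equality axioms provable, and it does not change $\theta$ or the $\sigma_j$.

\emph{Instantiation axioms.}
We may assume that $x$ does not occur in $t$ in any axiom $(\forall x. \psi) \rightarrow \psi[x/t]$ of the given proof.
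Otherwise, first derive $(\forall x. \psi) \rightarrow \forall z. \psi[x/z]$ for a fresh $z$ and then instantiate $z$.

\subsubsection*{Diagrams}

The \emph{address} of a subterm occurrence in a term is the word of argument positions that leads to it from the root.
Let $\Pi$ be the set of all factors of addresses in the terms of the proof and the axioms, including the empty word $\epsilon$.
Then $|\Pi| = O(n^2)$.

For $p \in \Pi$, let $\T_p$ be the set of terms $t$, over the variables and function symbols at hand, such that $pq \in \Pi$ for every address $q$ in $t$.
For $p \notin \Pi$, let $\T_p := \emptyset$.
We note three properties.
\begin{itemize}
	\item $\T_p \subseteq \T_{p'}$ whenever $p'$ is a suffix of $p$.
	\item For $p \in \Pi$, we have $f(s_1, \ldots, s_k) \in \T_p$ if and only if $s_i \in \T_{pi}$ for all $i$.
	\item A subterm that occurs at address $p$ in the proof belongs to $\T_p$.
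\end{itemize}
For a set $X$ of variables, let $\T(X)$ consist of the terms in $\T_\epsilon$ whose variables lie in $X$.
Such a term is a labeling of a subset of $\Pi$ by symbols, so $\T(X)$ is small.

A set $S \subseteq \T_\epsilon$ is \emph{closed} if, together with $f_j(\vec s)$, it contains the entries of $\vec s$ and of $\vec t_j[\vec x/\vec s]$.
Every $\T(X)$ is closed.

\begin{definition}[Diagram]
	A \emph{diagram} on a closed set $S$ consists of an element $v_t$ for each $t \in S$ and an equivalence relation $\sim_p$ on $S \cap \T_p$ for each $p \in \Pi$, subject to the following conditions.
	\begin{enumerate}[label=(D\arabic{*})]
		\item If $s \sim_p t$, then $v_s = v_t$, and $s \sim_{p'} t$ for every suffix $p'$ of $p$.
		\item If $f(\vec s)$ and $f(\vec s\,')$ lie in $S \cap \T_p$ and $s_i \sim_{pi} s'_i$ for all $i$, then $f(\vec s) \sim_p f(\vec s\,')$.
		\item For $f_j(\vec s) \in S$, the formula $\varphi_j$ holds of the elements assigned to $\vec s$, $\vec t_j[\vec x/\vec s]$, and $f_j(\vec s)$.
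	\end{enumerate}
\end{definition}

We represent a diagram by first-order variables.
There is a variable $v_t$ for each term $t$, and a variable for each triple $(p,s,t)$.
The statement $s \sim_p t$ means that the latter variable equals a fixed parameter $o$.
Being a diagram on $S$ is then expressed by a small relational conjunction.
For $S = \T(X)$ we call it $\Delta_X$.
If $X \subseteq Y$, every conjunct of $\Delta_X$ is a conjunct of $\Delta_Y$.
We write $Xx$ for $X \cup \{x\}$.

\begin{lemma}[Extension of diagrams]\label{lem:ext}
	The following statements have small $\He$-proofs from the $\sigma_j$.
	\begin{enumerate}[label=(\alph{*})]
		\item A diagram on a closed set extends to any larger closed set. The elements $v_x$ for new variables $x$ may be prescribed.
		\item If $x \notin X$ and $t \in \T(X)$, then a diagram on $\T(X)$ extends to $\T(Xx)$ so that $x \sim_p t$ for all $p$ with $t \in \T_p$.
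		\item If $X \subseteq Y$ and $x \notin Y$, then diagrams on $\T(Y)$ and $\T(Xx)$ that agree on $\T(X)$ have a common extension to $\T(Yx)$.
	\end{enumerate}
\end{lemma}
\begin{proof}
	If the universe has only one element, all the relations $\sim_p$ are total, and the statements follow at once from the $\sigma_j$.
	Otherwise we can give the variable for $(p,s,t)$ any truth value we like, and we argue as follows.

	(a) Add the new terms one at a time, ordered by size and then by the index of their head symbol.
	The set $S$ of terms treated so far stays closed.
	A new variable is placed in singleton classes.

	Let $t = f_j(\vec s)$ be new, and let $t \in \T_p$.
	A \emph{$p$-match} is a term $f_j(\vec s\,') \in S \cap \T_p$ with $s_i \sim_{pi} s'_i$ for all $i$.
	By (D2), all $p$-matches lie in one $\sim_p$-class.
	Put $t$ into this class, or into a singleton class if there is no $p$-match.
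	This establishes (D2), since $t$ is not an argument of any term in $S$.
	By (D1), a $p$-match is a $p'$-match for every suffix $p'$ of $p$.
	So the suffix condition in (D1) is preserved.

	If there is no $\epsilon$-match, choose $v_t$ by $\sigma_j$.
	If $f_j(\vec s\,')$ is an $\epsilon$-match, let $v_t$ be the element assigned to it.
	By (D1), $\vec s$ and $\vec s\,'$ are assigned the same elements.
	By (D2) and (D1), so are $\vec t_j[\vec x/\vec s]$ and $\vec t_j[\vec x/\vec s\,']$, because the arguments of these terms are initial segments of $\vec s$ and $\vec s\,'$.
	Thus (D3) carries over from the match to $t$.

	(b) Set $v_x := v_t$.
	Put $x$ into the $\sim_p$-class of $t$ if $t \in \T_p$, and into a singleton class otherwise.
	The set of $p$ with $t \in \T_p$ is closed under suffixes, so (D1) holds.
	There are no new instances of (D2) or (D3).
	Now apply (a).

	(c) The union of $\T(Y)$ and $\T(Xx)$ is closed, and their intersection is $\T(X)$.
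	For $s \in \T(Y) \cap \T_p$ and $t \in \T(Xx) \cap \T_p$, declare $s$ and $t$ to be $\sim_p$-equivalent if $s \sim_p u \sim_p t$ for some $u \in \T(X) \cap \T_p$.
	This gives an equivalence relation on the union that restricts to the two given ones.
	Conditions (D1) and (D3) are inherited.

	For (D2), the only new case has $f(\vec s) \in \T(Y)$ and $f(\vec s\,') \in \T(Xx)$.
	Then $s_i \sim_{pi} u_i \sim_{pi} s'_i$ for suitable $u_i \in \T(X) \cap \T_{pi}$.
	The term $f(\vec u)$ lies in $\T(X) \cap \T_p$.
	So $f(\vec s) \sim_p f(\vec u) \sim_p f(\vec s\,')$ by (D2) in the two diagrams.
	Again, (a) completes the extension.

	It remains to bound the size of the formal proofs.
	Each construction has a small number of steps.
	In each step, the new variables are specified by small formulas in the old ones, and a small number of conjuncts has to be verified.
	Each verification distinguishes cases according to $O(n)$ terms, namely the matches or the intermediate terms $u$.
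	This gives a small number of cases, each settled directly from the old conjuncts.
\end{proof}

\subsubsection*{Translating the proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
	For formulas $\psi$ occurring in the given proof, define $\psi^*$ as follows.
	Let $R(t_1, \ldots, t_k)^* := R(v_{t_1}, \ldots, v_{t_k})$, and let $*$ commute with the connectives.
	For $X := \free(\forall x. \psi)$, let
	\[ (\forall x. \psi)^* := \forall \vec d_{X,x}.\; \Delta_{Xx} \rightarrow \psi^*, \]
	where $\vec d_{X,x}$ lists the diagram variables of $\T(Xx)$ that do not belong to $\T(X)$.
	The formula $\psi^*$ is small.
	Apart from $o$, its free variables are diagram variables of $\T(\free(\psi))$.

	We need three families of small proofs.
	First, for $Y \supseteq \free(\forall x. \psi)$ with $x \notin Y$, we have
	\begin{equation}\label{eq:weak}
		\Delta_Y \;\rightarrow\; \bigl( (\forall x. \psi)^* \leftrightarrow \forall \vec d_{Y,x}.\; \Delta_{Yx} \rightarrow \psi^* \bigr).
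	\end{equation}
	From left to right, restrict the larger diagram.
	From right to left, use Lemma~\ref{lem:ext}(c).

	Second, let $\xi(\vec z)$ be relational and let $\vec t$ be substitutable for $\vec z$.
	Write $v_{\vec t}$ for the tuple of variables assigned to $\vec t$.
	Whenever $\xi(\vec t)$ is a subformula of $\theta$ or of a Skolem axiom, we have
	\begin{equation}\label{eq:rel}
		\Delta_{\free(\xi(\vec t))} \;\rightarrow\; \bigl( \xi(\vec t)^* \leftrightarrow \xi(v_{\vec t}) \bigr).
	\end{equation}
	This follows by induction on $\xi$.
	The quantifier step uses Lemma~\ref{lem:ext}(a) with a prescribed element for the new variable.

	Third, consider an axiom $(\forall x. \psi) \rightarrow \psi[x/t]$ with $x$ free in $\psi$.
	Let $x \sim t$ abbreviate the conjunction of $x \sim_p t$ over all $p$ with $t \in \T_p$.
	Let $\xi$ be a subformula of $\psi$ that is not in the scope of a quantifier on $x$, and let $Z := \free(\xi) \cup \free(t) \cup \{x\}$.
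	Then
	\begin{equation}\label{eq:subst}
		\Delta_Z \wedge x \sim t \;\rightarrow\; \bigl( \xi^* \leftrightarrow \xi[x/t]^* \bigr).
	\end{equation}
	Suppose $\xi$ is an atom, and let $s$ be a subterm at address $p$ in one of its arguments.
	Both $s$ and $s[x/t]$ occur at address $p$ in the proof, so both lie in $\T_p$.
	Induction on $s$ with (D2) gives $s \sim_p s[x/t]$.
	For $p = \epsilon$, condition (D1) yields (\ref{eq:subst}).
	Connectives are immediate, and so is the case where $x$ is not free in $\xi$.
	If $\xi = \forall y. \xi'$ and $x$ is free in $\xi$, then $y \notin Z$, because $t$ is substitutable.
	Apply (\ref{eq:weak}) with $Y = Z$ to both sides, and use the induction hypothesis for $\xi'$.

	We now derive $\Delta_{\free(\psi)} \rightarrow \psi^*$ for every line $\psi$ of the given proof, in order.
	\begin{itemize}
		\item A propositional axiom translates into a propositional axiom.
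		\item A Skolem axiom follows from (\ref{eq:rel}) and (D3).
		\item For modus ponens, extend the diagram to the free variables of the premises by Lemma~\ref{lem:ext}(a).
		\item For generalization, let $Y := \free(\chi \rightarrow \forall x. \psi)$. The premise gives $\Delta_{Yx} \rightarrow (\chi^* \rightarrow \psi^*)$. No variable of $\vec d_{Y,x}$ is free in $\chi^*$ or $\Delta_Y$. So we may generalize over these variables and apply (\ref{eq:weak}).
		\item For an instantiation axiom with free variables $Y$, assume $\Delta_Y$ and $(\forall x. \psi)^*$. If $x$ is free in $\psi$, extend the diagram to $\T(Yx)$ with $x \sim t$, by Lemma~\ref{lem:ext}(b). Then (\ref{eq:weak}) gives $\psi^*$, and (\ref{eq:subst}) gives $\psi[x/t]^*$. If $x$ is not free in $\psi$, any extension provided by Lemma~\ref{lem:ext}(a) will do.
	\end{itemize}
	The last line yields $\Delta_\emptyset \rightarrow \theta^*$, and (\ref{eq:rel}) turns this into $\Delta_\emptyset \rightarrow \theta$.
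	A diagram on $\T(\emptyset)$ exists by Lemma~\ref{lem:ext}(a), so $\theta$ follows.
	We have used polynomially many small proofs, and hence the whole proof is small.
\end{proof}

\section{Skolemization and Automated Reasoning}\label{sec:ar}

A prover that is asked to refute a sentence $\chi$ in negation normal form usually refutes its Skolem normal form $\Sk(\chi)$ instead.
This is obtained by replacing each existentially quantified variable with a term $f(\vec x)$, where $\vec x$ lists the universally quantified variables in whose scope it lies, from the outside in.
Our results determine the cost of recovering a refutation of $\chi$ itself when the prover may use arbitrary lemmas.

\begin{corollary}\label{cor:nf}
	\begin{enumerate}[label=(\arabic{*})]
		\item There are relational sentences $\chi_n$ such that $\Sk(\chi_n)$ has short $\He$-refutations, while for large $n$ every $\He$-refutation of $\chi_n$ has size at least $\tow(n-2)$.
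		\item If $\chi$ is equality-free, and $\chi$ and an $\Hi$-refutation of $\Sk(\chi)$ have total size $n$, then $\chi$ has an $\Hi$-refutation of size $2^{n^{O(1)}}$. This bound is optimal up to the degree of the polynomial.
	\end{enumerate}
\end{corollary}
\begin{proof}
	For (1), let $\chi_n$ be the negation normal form of $(\forall x \exists y. F(x,y)) \wedge T_n$.
	Then $\Sk(\chi_n)$ has the conjunct $\forall x. F(x,f(x))$ and implies $T_n$ by a short proof.
	Apply Theorem~\ref{thm:main}.
	Optimality in (2) follows from Theorem~\ref{thm:lower} in the same way.

	For the upper bound in (2), associate with each subformula $\exists y. \psi$ of $\chi$ the formula $\varphi_j := (\exists y. \psi) \rightarrow \psi$.
	Let $\vec t_j$ consist of the Skolem terms of the enclosing existential variables.
	Ordered from the outside in, these data form a system of Skolem axioms, and all $\sigma_j$ have short proofs.
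	From these axioms, $\chi \rightarrow \Sk(\chi)$ has a short proof by induction on $\chi$.
	Apply Theorem~\ref{thm:upper} to $\theta := \neg\chi$.
\end{proof}

So in logic with equality, no elementary procedure can turn all refutations of Skolem normal forms into first-order refutations of the input.
For resolution proofs, de Nivelle \cite{deNivelle05} gives a polynomial translation that replaces Skolem functions by relations.
Corollary~\ref{cor:nf} shows that no such translation exists once arbitrary quantified lemmas about Skolem functions are admitted, with or without equality.

The same lower bound applies to Hilbert's $\varepsilon$-operator.
Extend $\He$ by $\varepsilon$-terms, with their critical axioms and their equality axioms.
Substituting $\varepsilon y. F(x,y)$ for $f(x)$ turns the short proofs for $\varphi_0$ in Theorem~\ref{thm:main} into short proofs in this calculus.
Hence the second $\varepsilon$-theorem for logic with equality has non-elementary cost, even if the resulting proof may contain cuts.

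\section{Related and Future Work}\label{sec:related}

The closest earlier results are those of Avigad \cite{Avigad03} and of Baaz, Hetzl, and Weller \cite{BHW12}.
Avigad forces with finite approximations of the Skolem function, which the theory must be able to code.
Our sentences $T_n$ code finite sets of numbers but not finite sets of tokens, and Theorem~\ref{thm:main} shows that his hypothesis cannot be dropped.
The bounds in \cite{BHW12} concern cut-free proofs, and a lower bound for such proofs does not carry over to proofs with cuts.
Likewise, the non-elementary gaps between different Skolemizations found by Baaz and Leitsch \cite{BL94} concern Herbrand complexity.
The non-elementary succinctness gap between SF and $\exists^*\forall^*$ sentences \cite{Voigt17} concerns the length of formulas rather than proofs.

We use several known ideas.
Colorings that can be amalgamated locally but do not exist globally go back to Monk's work on cylindric algebras and on provability with finitely many variables \cite{Monk69, Monk71}; see also \cite{HHM02}.
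Lemmas~\ref{lem:amalg} and~\ref{lem:sound} adapt this method, with Lemma~\ref{lem:trap} in the role of Ramsey's Theorem.
The shortening of inductive formulas in Lemma~\ref{lem:short} is Solovay's technique, presented in \cite{Pudlak98}.
It is closely related to the lower bounds for cut elimination by Statman \cite{Statman79} and Orevkov \cite{Orevkov82}.
What we add is the observation that a Skolem function moves Monk's coloring onto the numbers, where shortening applies.
The diagrams in Theorem~\ref{thm:upper} are inspired by Fra\"iss\'e amalgamation and by generic Skolem expansions \cite{Winkler75}.
Proposition~\ref{prop:SF} restates range-restricted Skolemization \cite{SVW16} in terms of proof size.

Theorem~\ref{thm:dichotomy} covers one universally quantified variable, and it would be interesting to extend it to several.
We do not know the cost of elimination for the $\forall\forall\forall\exists$ sentence describing a total preorder without a maximal element.
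That sentence is not equivalent to one in SF, yet a single witness serves any finite set of arguments.
We have also not determined the exact height of the tower in Theorem~\ref{thm:main}, nor the best exponent in Theorem~\ref{thm:upper}.

\end{document}
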